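\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\f}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}

\begin{document}

\title{Flag manifolds are determined by their tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

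\begin{abstract}
Let $N$ be the Carnot group of real $n\times n$ unitriangular matrices, $n\ge7$. We show that a locally compact metric space whose weak tangents are uniformly quasisymmetric to $N$ is a real analytic manifold, locally modelled in a canonical way on the manifold of complete flags in $\R^n$. If it is compact and simply connected, it is homeomorphic to $\operatorname{Spin}(n)$. This follows from a Reifenberg theorem, with a locally homogeneous conclusion, for all rigid Carnot groups whose second Tanaka cohomology lies in negative degrees. The Reifenberg theorem fails for $n=4,5,6$. We also treat complex and quaternionic flags.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be the group of real upper triangular $n\times n$ matrices with unit diagonal, with its Carnot--Carath\'eodory distance $d_{CC}$. It is an open cell in the manifold $\f$ of complete flags in $\R^n$. Let $G$ be the group of diffeomorphisms of $\f$ generated by $\operatorname{PGL}(n,\R)$ and the orthogonal complement map. Kleiner, M\"uller and Xie \cite{KMX} proved that for $n\ge4$ every quasiconformal homeomorphism between domains in $\f$ comes from $G$. Thus quasiconformal coordinates are unique up to $G$ whenever they exist. The subject of this paper is existence. We start with a bare metric space and construct coordinates from its tangent cones.

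Fix a distortion function $\eta$. A metric space $(X,d)$ \emph{has $\eta$-quasisymmetric $N$-tangents} if, whenever $x_k\to x$ in $X$ and $r_k\to0$, a subsequence of $(X,d/r_k,x_k)$ converges in the pointed Gromov--Hausdorff sense to an $\eta$-quasisymmetric image of $N$. A \emph{flag structure} on $X$ is a maximal atlas of homeomorphisms onto open subsets of $\f$ whose transition maps locally agree with elements of $G$. It is \emph{adapted} if its own charts can serve as the Gromov--Hausdorff approximations (Definition~\ref{def_flat}).

\begin{theorem}\label{thm_main}
Let $n\ge7$. A locally compact metric space with $\eta$-quasisymmetric $N$-tangents has a unique adapted flag structure. Every locally quasisymmetric homeomorphism between two such spaces is an isomorphism of flag structures.
\end{theorem}

The space is not assumed to be a manifold, to be geodesic, or to carry any measure or distribution. No rate of convergence to the tangents is assumed. Nevertheless the hypothesis controls the global topology.

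\begin{corollary}\label{cor_compact}
Let $n\ge7$. A compact, connected, simply connected metric space with $\eta$-quasisymmetric $N$-tangents is homeomorphic to the universal cover $\operatorname{Spin}(n)$ of $\f$.
\end{corollary}

There is also a version with fixed base points.

\begin{corollary}\label{cor_pointwise}
Let $n\ge7$ and let $X$ be locally compact. Suppose that for each $x\in X$ there is a distortion function $\eta_x$ such that every sequence $(X,d/r_k,x)$ with $r_k\to0$ subconverges to an $\eta_x$-quasisymmetric image of $N$. Then an open dense subset of $X$ carries a flag structure.
\end{corollary}

We deduce these results from a theorem about general Carnot groups. Let $N$ now be any Carnot group that is \emph{rigid}, meaning that the Tanaka prolongation $\fg$ of its Lie algebra $\fn$ is finite dimensional \cite{T1,OW}. Then $N$ is an open subset of a homogeneous space $M=G/P$, where $G$ has Lie algebra $\fg$; see Section~\ref{sec_prelim}. Write $o$ for the identity of $N$. We fix one of the following families $\D$ of metrics on $N$:
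\begin{enumerate}
\item[(a)] $\D=\{d_{CC}\}$;
\item[(b)] $\D=\D_\eta$, the metrics $d'$ for which the identity $(N,d_{CC})\to(N,d')$ is $\eta$-quasisymmetric. In this case we assume that every quasisymmetric self-homeomorphism of $N$ is affine.
\end{enumerate}

\begin{definition}\label{def_flat}
An \emph{$\eps$-chart} of $X$ at $(x,r)$ is a map $\phi:B(x,r/\eps)\to N$, not necessarily continuous, with $\phi(x)=o$ and with the following property. For some $d'\in\D$,
$$|d'(\phi y,\phi z)-d(y,z)/r|\le\eps\quad\text{for all }y,z,$$
and every point of $B_{d'}(o,1/(2\eps))$ is within $d'$-distance $\eps$ of the image.

The space $X$ is \emph{$\eps$-flat} if it is locally compact and each point has a neighborhood $W$ such that $\eps$-charts exist at $(x,r)$ for all $x\in W$ and all $r$ below a positive constant depending on $W$. A $(G,M)$-structure on $X$ is \emph{$\eps$-adapted} if these $\eps$-charts can be taken to be charts of the structure. It is \emph{adapted} if it is $\eps$-adapted for all $\eps>0$.
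\end{definition}

\begin{theorem}\label{thm_general}
Let $N$ be a rigid Carnot group such that $H^2(\fn;\fg)$ is concentrated in negative degrees. For every sufficiently small $\eps'>0$ there is $\eps>0$ such that every $\eps$-flat metric space has a unique $\eps'$-adapted $(G,M)$-structure.
\end{theorem}

This covers the nilradical of every parabolic subalgebra of a simply laced real simple Lie algebra, provided that the step is at least $6$ (Lemma~\ref{lem_kostant}). For real flags the resulting range is exact.

\begin{theorem}\label{thm_sharp}
For the real unitriangular group with $n=4,5,6$, the conclusion of Theorem~\ref{thm_general} is false. For $n=4,5$ there is even a subriemannian Lie group all of whose weak tangents are isometric to $N$, and which has no adapted flag structure.
\end{theorem}

We do not claim that the charts in Theorem~\ref{thm_main} are quasisymmetric. We also leave open whether Theorem~\ref{thm_main} itself holds for $n=6$.

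\subsection*{Background and historical notes}
The Euclidean model for Theorem~\ref{thm_general} is the metric Reifenberg theorem of Cheeger and Colding \cite{CC}; see also David and Toro \cite{DT}. There the conclusion is that $X$ is a manifold with bi-H\"older charts. No restriction on the global topology can follow, since every Riemannian manifold satisfies the hypothesis. Wu \cite{W} showed that even a sphere with Euclidean weak tangents need not be quasisymmetric to the round one.

Le Donne \cite{LD} proved that almost everywhere unique tangents of geodesic doubling spaces are Carnot groups, and asked what follows from having Carnot tangents. Le Donne and Young \cite{LY} showed that a smooth subriemannian manifold with constant tangent $N$ is $N$-rectifiable.

The closest earlier result is the flatness theorem of Tanaka and Yamaguchi \cite{T2,Y}. For simple $\fg$, if $H^2(\fn;\fg)$ vanishes in positive degrees, then every \emph{smooth} distribution with symbol $\fn$ is locally equivalent to the standard one. Theorem~\ref{thm_general} reaches the same conclusion for metric spaces. For real flags the smooth theorem holds when $n\ge6$, so by Theorem~\ref{thm_sharp} the two thresholds differ.

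\subsection*{Discussion of the proof}
Approximate charts at nearby points and comparable scales differ almost by affine maps. In case (b) this is where the rigidity theorem of \cite{KMX} enters. The affine maps form an approximate cocycle, and we must correct it to an exact $G$-valued cocycle.

The idea of using a vanishing theorem to deform an almost flat connection to a flat one is due to Min-Oo and Ruh \cite{MR}, in the Riemannian setting. Here the correction comes from the dilations. We recompute each transition map from the transition maps at a much smaller scale. Their failure to form a cocycle is a closed $\fg$-valued $2$-form. Its components of negative degree shrink on passing to the larger scale. The other components may grow, but they can be removed by a differential homotopy operator of the kind used by Rumin \cite{R} and by Calderbank and Diemer \cite{CD}. Each step halves the error at all points and scales at once.

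\subsection*{Organization of the paper}
Sections~\ref{sec_prelim} and \ref{sec_children} contain the linear estimates and the comparison of scales. The cocycle is corrected in Section~\ref{sec_cocycle}, and Theorem~\ref{thm_general} is proved in Section~\ref{sec_charts}. Section~\ref{sec_flags} treats real, complex and quaternionic flags. Section~\ref{sec_sharp} contains the counterexamples.

\section{Preliminaries}\label{sec_prelim}

\subsection{The prolongation and the model space}
Let $N$ be a rigid Carnot group, with $\fn=V_1\oplus\dots\oplus V_s$ and dilations $\delta_\mu$. We identify $N$ with $\fn$ by the exponential map and fix a Euclidean norm $|\cdot|$. An \emph{affine} map is a graded automorphism followed by a left translation $\ell_z$.

The prolongation $\fg=\bigoplus_j\fg_j$ has $\fg_{-j}=V_j$ for $j>0$, and $\fg_0$ consists of the graded derivations of $\fn$. The complex $\mathcal C^k=\operatorname{Hom}(\Lambda^k\fn,\fg)$ is graded by the amount by which a cochain raises degree, and its differential $\partial$ preserves this grading. By the definition of the prolongation, no nonzero element of $\fg_{\ge0}$ commutes with $\fn$, and $H^1(\fn;\fg)$ is concentrated in negative degrees.

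Since $\fg_0$ contains the grading element and all graded derivations of $\fn$, the algebra $\fg$ has trivial center and only inner derivations. Let $G$ be the open subgroup of $\Aut(\fg)$ generated by the identity component and the graded automorphisms of $\fn$. Let $P$ be the stabilizer of $\fg_{\ge0}$ and put $M=G/P$. Then $M$ is connected, and $G$ acts on it analytically and effectively. The $N$-orbit of the base point is an open copy of $N$, on which the affine group, a subgroup of $G$, acts in the usual way. In the left invariant frame, $\xi\in\fg$ induces on $N$ the vector field
\begin{equation}\label{eq_field}
z\longmapsto\operatorname{pr}_{\fn}\Ad(z^{-1})\xi .
\end{equation}
We give $G$ a left invariant Riemannian metric, and write $g=g'+O(t)$ for $\dist(g,g')=O(t)$.

\begin{lemma}\label{lem_topology}
If $g_k\in G$ converge pointwise to the identity on a nonempty open subset of $N$, then $g_k\to1$ in $G$.
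\end{lemma}

\begin{proof}
Only the identity fixes every point of the open set. Stabilizers are cut out by polynomial equations, so finitely many of these points have trivial common stabilizer. The group $G$ is semialgebraic, so the orbit of this tuple in a product of Grassmannians of $\fg$ is locally closed. Hence the orbit map is a homeomorphism onto its image.
\end{proof}

\subsection{Model metrics and transition maps}
Call $d'\in\D$ \emph{normalized} if
$$\sup\{d'(o,z)\mid d_{CC}(o,z)\le1\}=1.$$
Composing an $\eps$-chart with a dilation, we may always assume that its metric is normalized. The normalized metrics form a compact family for locally uniform convergence, and they are uniformly proper and uniformly doubling \cite[Chapters 10--11]{H}.

Every similarity between two normalized metrics is affine. In case (a) this is \cite{LO}, and in case (b) it is our assumption. These similarities are uniformly quasisymmetric for $d_{CC}$, so they have the form
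\begin{equation}\label{eq_form}
\al=\ell_z\circ\delta_\mu\circ\kappa,
\end{equation}
where $\kappa$ lies in a fixed compact set of graded automorphisms.

\begin{lemma}\label{lem_transition}
Fix $R\ge1$. Let $\phi,\phi'$ be normalized $\eps$-charts at $(x,r)$ and $(x',r')$, where $1/R\le r'/r\le R$ and $d(x,x')\le Rr$. Then there is a map $\al$ of the form \eqref{eq_form}, in a compact set depending only on $R$, such that
$$\sup_{B(x,Rr)}|\phi-\al\circ\phi'|$$
tends to $0$ with $\eps$, uniformly in all the data.
\end{lemma}

\begin{proof}
Take a sequence of such data with $\eps\to0$. Along a subsequence the two metrics and the ratios $r'/r$ converge. By the Arzel\`a--Ascoli argument, the relations $\{(\phi'y,\phi y)\}$ subconverge to the graph of a surjective similarity between the limit metrics. Its ratio lies in $[1/R,R]$ and it moves $o$ a bounded distance. Such similarities form a compact set of affine maps.
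\end{proof}

The map $\al$ is determined by this relation up to an error that tends to $0$ with $\eps$.

\subsection{The twisted de Rham complex}
Let $\om$ be a $\fg$-valued $k$-form on an open subset of $N$. Its expression in the moving frame is
$$\hat\om(z)=\Ad(z^{-1})(\ell_z^*\om)_o\in\mathcal C^k.$$
Write $\om=\om^-+\om^+$, where $\hat\om^-$ collects the components of negative degree and $\hat\om^+$ the others. In this frame
$$d=\partial+\sum_iX_i^*\wedge X_i,$$
where $(X_i)$ is a graded basis of left invariant vector fields. The sum strictly raises degree. So the forms with $\om^-=0$ make up a subcomplex $\Omega_+$.

For affine $\al$ put $\al_*\om=\Ad(\al)(\al^{-1})^*\om$. This operation commutes with $d$ and with $\om\mapsto\om^-$. Left translations preserve the frame, and $\delta_\mu$ multiplies components of degree $j$ by $\mu^{-j}$. Hence, for $\al$ as in \eqref{eq_form} with $\mu\le1$,
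\begin{equation}\label{eq_gain}
|(\al_*\om)^{-}(\al y)|\le C\mu\,|\om(y)|,
\end{equation}
where forms are measured in the moving frame.

Let $Q\subset N$ be an open cube. With $m$ a large integer depending on $N$, define seminorms on smooth $1$-forms and functions by
$$\|\om\|_Q=\|\om^-\|_{H^{-m}(Q)},\qquad \|v\|_Q=\|v^-\|_{H^{-2m}(Q)}.$$
They are bounded by a multiple of the supremum of the negative part. They behave continuously under restriction and under $\al_*$. By \eqref{eq_field} and effectiveness,
\begin{equation}\label{eq_const}
|\xi|\le C\|\xi\|_Q\quad\text{for every constant }\xi\in\fg.
\end{equation}

\begin{lemma}\label{lem_linear}
For forms that are smooth on $\bar Q$ the following hold.
\begin{enumerate}
\item For each function $v$ there is $\xi\in\fg$ with $\|v-\xi\|_Q\le C\|dv\|_Q$.
\item Suppose that $H^2(\fn;\fg)$ is concentrated in negative degrees. For each $1$-form $\om$ there is a function $u$ with
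$$\|\om-du\|_Q\le C\sup_Q|(d\om)^-|,\qquad \|u\|_{C^1}\le C\|\om\|_{C^l},$$
where $l$ depends only on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=1$ for (1) and $k=2$ for (2). The complex $\mathcal C_{\ge0}$ is exact at $\mathcal C^k_{\ge0}$. So there is a degree preserving linear map $\partial^\dagger$ on $\mathcal C_{\ge0}$, lowering form degree by one, with $\partial\partial^\dagger+\partial^\dagger\partial=1$ on $\mathcal C^k_{\ge0}$. The operator $S=1-d\partial^\dagger-\partial^\dagger d$ on $\Omega_+$ commutes with $d$. On $\Omega^k_+$ it strictly raises degree, so $S^j=0$ there for some $j$. Therefore the differential operator $\mathcal H=\partial^\dagger(1+S+\dots+S^{j-1})$ satisfies $d\mathcal H+\mathcal Hd=1$ on $\Omega^k_+$.

If $\beta$ is a closed $k$-form, then $d(\beta^+)=-(d(\beta^-))^+$. Thus
\begin{equation}\label{eq_homotopy}
\beta=d\mathcal H\beta^++\mathcal R\beta,\qquad \mathcal R\beta:=\beta^--\mathcal H\bigl(d(\beta^-)\bigr)^+ .
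\end{equation}
The form $\mathcal R\beta$ is closed, and it is obtained by applying a differential operator to $\beta^-$ alone. Let $m$ bound the order of this operator.

Let $\mathcal P$ be the regularized Poincar\'e operator of $Q$. It is bounded on $H^j(Q)$ for every $j\in\mathbb Z$, and $d\mathcal P$ is the identity on closed forms of positive degree \cite{CM}.

For (1), take $\beta=dv$. By \eqref{eq_homotopy} the function $v-\mathcal H\beta^+-\mathcal P\mathcal R\beta$ is a constant $\xi$. So $(v-\xi)^-=(\mathcal P\mathcal R\beta)^-$, which gives the estimate.

For (2), take $\beta=d\om$. The form $\om-\mathcal H\beta^+-\mathcal P\mathcal R\beta$ is closed; let $u$ be its image under $\mathcal P$. Then $(\om-du)^-=(\mathcal P\mathcal R\beta)^-$, which gives the first estimate. The second follows from the Sobolev embedding.
\end{proof}

\section{Comparing charts at different scales}\label{sec_children}

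Let $X$ be $\eps$-flat. We shall choose a small ratio $\rho>0$ first, and then take $\eps$ small in terms of $\rho$. Constants in $O(\cdot)$ depend only on $N$ and $\D$. Those in $O_\rho(\cdot)$ may also depend on $\rho$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\eps\to0$ with $\rho$ fixed, uniformly in $X$.

Fix a Euclidean ball $U\subset N$ about $o$ and $\psi\in C_c^\infty(U)$ with $0\le\psi\le1$, such that $\psi=1$ on $B_{d'}(o,2)$ for all normalized $d'$. Fix $D\ge1$ with $U\subset B_{d'}(o,D)$ for all such $d'$.

Choose a positive $1$-Lipschitz function $\tau$ on $X$ such that $\bar B(x,\tau(x))$ is compact and $\eps$-charts exist at $(x,r)$ for $r\le\tau(x)$. A pair $A=(x_A,r_A)$ is \emph{admissible} if $r_A<\eps\tau(x_A)$. For each admissible $A$, fix a normalized $\eps$-chart $\phi_A$. Admissible pairs are \emph{adjacent}, written $A\sim B$, if
$$\tfrac12\le r_A/r_B\le2,\qquad d(x_A,x_B)\le3D\max(r_A,r_B).$$
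For any two pairs within a fixed range of each other, which may depend on $\rho$, Lemma~\ref{lem_transition} provides $\al_{AB}$ with
$$\phi_A=\al_{AB}\phi_B+o(1).$$
We take $\al_{AA}=1$. For $A\sim B$ these maps lie in a compact set that is independent of $\rho$. Choose open cubes $Q_0\Subset Q_1\Subset Q_2\Subset Q_3$ about $o$ such that $\al^{\pm1}(\bar Q_i)\subset Q_{i+1}$ for all $\al$ in this set. Choose $L\ge2$ with $\bar Q_3\subset B_{d'}(o,L-1)$ for all normalized $d'$.

Assume $\eps\le1/(2L)$. If $A$ is admissible, then so is every $(y,t)$ with $d(x_A,y)\le Lr_A$ and $t\le r_A/2$. For each $A$ choose a maximal $\rho r_A$-separated subset of $B(x_A,Lr_A)$. The pairs $a=(y,\rho r_A)$, with $y$ in this subset, are the \emph{children} of $A$. Put
$$U_a=\al_{Aa}(U),\qquad\psi_a=\psi\circ\al_{Aa}^{-1}.$$

\begin{lemma}\label{lem_children}
If $\eps$ is small in terms of $\rho$, the following hold.
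\begin{enumerate}
\item The dilation factor of $\al_{Aa}$ in \eqref{eq_form} is at most $\mu(\rho)$, where $\mu(\rho)\to0$ as $\rho\to0$.
\item There are $O_\rho(1)$ children of $A$, each adjacent to $O(1)$ others. The sets $\{\psi_a=1\}$ cover $\bar Q_3$.
\item There is $c_\rho>0$ with the following property. If $A\sim B$, and $a,b$ are children of $A,B$ such that $U_a$ and $\al_{AB}(U_b)$ are at Euclidean distance at most $c_\rho$, then $a\sim b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). The set $\phi_a(B(x_a,r_a))$ is $o(1)$-dense in a fixed ball about $o$. Its image under $\al_{Aa}$ is $o(1)$-close to $\phi_A(B(x_a,r_a))$, which has diameter at most $2\rho+\eps$ in a normalized metric. This forces the dilation factor to be small.

(2). The counts follow from uniform doubling, using $\phi_A$ and $\phi_a$ respectively. A point $z\in\bar Q_3$ is $o(1)$-close to $\phi_A(y)$ for some $y\in B(x_A,Lr_A)$, and $d(y,x_a)\le r_a$ for some child $a$. Then $\al_{Aa}^{-1}z=\phi_a(y)+o(1)$, so $\psi_a(z)=1$.

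(3). Points of the two sets are $o(1)$-close to $\phi_A(y)$ and $\phi_A(y')$, where $d(y,x_a)\le(D+\frac14)r_a$ and $d(y',x_b)\le(D+\frac14)r_b$. If the points are within $c_\rho$ and $c_\rho$ is small, then $d(y,y')\le r_a/4$. Finally $r_a/r_b=r_A/r_B$.
\end{proof}

Let $I_A$ be the set of children with $U_a\cap Q_2\neq\emptyset$. For small $\rho$ these satisfy $U_a\subset Q_3$. The functions
$$\chi_a=\psi_a\Big/\sum_{b\in I_A}\psi_b,\qquad a\in I_A,$$
form a partition of unity on $\bar Q_2$, with derivatives of each order $O_\rho(1)$. When $A\sim B$ and we work in the coordinates of $A$, the symbols $U_b$ and $\chi_b$, for $b\in I_B$, stand for $\al_{AB}(U_b)$ and $\chi_b\circ\al_{AB}^{-1}$. These $\chi_b$ form a partition of unity on $\bar Q_1$.

Let $\si$ be the supremum of the distances
\begin{equation}\label{eq_sigma}
\dist(\al_{AB}\al_{BC},\al_{AC}),\qquad\dist(\al_{Aa}\al_{ab},\al_{AB}\al_{Bb}).
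\end{equation}
The first is taken over pairwise adjacent triples, and the second over $A\sim B$ and adjacent children $a$ of $A$ and $b$ of $B$. Then $\si=o(1)$.

In the proofs below there will be a small number $\Delta\ge\si$. We write $\theta$ for any quantity of the form $O(\mu(\rho))+O_\rho(\Delta)$. It can be made as small as we like by choosing first $\rho$ and then $\Delta$. An element $w\in\fg$ is \emph{$t$-small at $a\in I_A$} if
$$w=\Ad(\al_{Aa})\,O(t)+O_\rho(\Delta t).$$
A form $\om$ is \emph{$t$-thin} if $\sup|\om^-|\le\theta t$.

\begin{lemma}\label{lem_thin}
Let $A\sim B$. Suppose that at each point $z$ of a cube, $\om$ is a sum of $O(1)$ terms $\lambda\otimes w$ of the following kind. The form $\lambda$ is a product of at most three factors $\chi_b$ or $d\chi_b$ with $b\in I_A\cup I_B$, and $w$ is $t$-small at some $a\in I_A$ with $z\in U_a$. Then $\om$ is $t$-thin.
\end{lemma}

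\begin{proof}
A factor that is nonzero at $z$ has $b\sim a$. The maps $\al_{Aa}^{-1}\al_{AB}\al_{Bb}$ and their analogues for $b\in I_A$ lie in a compact set independent of $\rho$. By Lemma~\ref{lem_children}(2), it follows that $\al_{Aa}^*\lambda=O(1)$ on $U$. So \eqref{eq_gain} bounds the contribution of $\Ad(\al_{Aa})O(t)$ by $O(\mu(\rho)t)$. The rest contributes $O_\rho(\Delta t)$.
\end{proof}

\section{Correction of approximate cocycles}\label{sec_cocycle}

A \emph{system} is a family $g=(g_{AB})$ of elements of $G$, indexed by adjacent pairs. Its \emph{deviation} and \emph{defect} are
$$\dev(g)=\sup\dist(g_{AB},\al_{AB}),\qquad e(g)=\sup\dist(g_{AB}g_{BC},g_{AC}),$$
the latter over pairwise adjacent triples. A system with defect $0$ is a \emph{cocycle}. The main result of this section is the following.

\begin{proposition}\label{prop_improve}
Suppose that $H^2(\fn;\fg)$ is concentrated in negative degrees. Let $\rho$ be small, and let $\eps$ be small in terms of $\rho$. For every system $g$ with $\dev(g)\le\si$ there is a system $g'$ with $\dev(g')\le\si$ and $e(g')\le e(g)/2$.
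\end{proposition}

\begin{corollary}\label{cor_cocycle}
Under the same assumptions there is a cocycle $g$ with $\dev(g)\le\si$.
\end{corollary}

\begin{proof}
Iterate the proposition, starting from $g=\al$. Each $g_{AB}$ stays in a compact ball, so the iterates have a cluster point in the product topology. It has defect $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_improve}]
Put $\Delta=\si$ and $e=e(g)$, so that $e=O(\Delta)$.

\medskip
\emph{Step 1. Developing the children.} Fix $A$. We construct $k_a=\al_{Aa}+O_\rho(\Delta)$, for $a\in I_A$, such that
\begin{equation}\label{eq_develop}
k_ag_{ab}=\exp(v_{ab})k_b,\quad v_{ab}=O_\rho(e),\qquad\text{whenever }U_a\cap U_b\ne\emptyset.
\end{equation}
For adjacent children put $\hat g_{ab}=\al_{Aa}g_{ab}\al_{Ab}^{-1}=1+O_\rho(\Delta)$. These satisfy the cocycle relation up to $O_\rho(e)$. Fix a triangulation of $\bar Q_3$ of mesh less than $c_\rho/4$, depending only on $\rho$. For each vertex $p$ choose a child $a(p)$ with $p\in U_{a(p)}$. The children chosen at the vertices of a simplex are pairwise adjacent.

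Transport along a maximal tree gives $h_p=1+O_\rho(\Delta)$ such that $h_p\hat g_{a(p)a(q)}=h_q+O_\rho(e)$ on the edges of the tree. Since the cube is simply connected, this relation then holds on all edges.

For $a\in I_A$ choose a vertex $p$ of a simplex meeting $U_a$, and put $k_a=h_p\hat g_{a(p)a}\al_{Aa}$. As $U_a$ is connected, another choice of $p$ changes $k_a$ by $O_\rho(e)$. If $U_a$ meets $U_b$, the same vertex can be used for both. This gives \eqref{eq_develop}.

\medskip
\emph{Step 2. Removing the curvature.} On $Q_2$ define
$$\om_A=\sum_{a,b\in I_A}\chi_a\,d\chi_b\otimes v_{ab}.$$
If $U_c\cap U_a\cap U_b\neq\emptyset$, then by \eqref{eq_develop}
$$\exp(v_{ca})\exp(v_{ab})\exp(-v_{cb})=k_c\,(g_{ca}g_{ab}g_{cb}^{-1})\,k_c^{-1}.$$
So $w_{cab}:=v_{ca}+v_{ab}-v_{cb}$ is $e$-small at $c$. On $U_c\cap Q_2$ we have
\begin{equation}\label{eq_local}
\om_A=d\Bigl(\sum_a\chi_av_{ca}\Bigr)+\sum_{a,b}\chi_a\,d\chi_b\otimes w_{cab}.
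\end{equation}
Hence $d\om_A$ is $e$-thin by Lemma~\ref{lem_thin}. Lemma~\ref{lem_linear}(2) yields a function $u_A$ with
\begin{equation}\label{eq_u}
\|\om_A-du_A\|_{Q_2}\le\theta e,\qquad\|u_A\|_{C^1}=O_\rho(e).
\end{equation}

We next normalize the $k_a$. Write $k_a=\exp(t_a)\al_{Aa}$ and set
$$T_A=u_A+\sum_a\chi_at_a.$$
The element $\log\hat g_{ab}$ is $\Delta$-small at $a$, hence so is $v_{ab}-t_a+t_b$. Therefore $\om_A+d\sum_a\chi_at_a$ is $\Delta$-thin, and $\|dT_A\|_{Q_2}\le\theta\Delta$. By Lemma~\ref{lem_linear}(1) and \eqref{eq_const} there is a constant $\xi=O_\rho(\Delta)$ with $\|T_A-\xi\|_{Q_2}\le\theta\Delta$.

Replace each $k_a$ by $\exp(-\xi)k_a$, and keep $u_A$. This changes $v_{ab}$ by $O_\rho(\Delta e)$ and $t_a$ by $-\xi+O_\rho(\Delta^2)$. So \eqref{eq_develop} and \eqref{eq_u} remain true, and now
\begin{equation}\label{eq_T}
\|T_A\|_{Q_2}\le\theta\Delta.
\end{equation}

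\medskip
\emph{Step 3. The new transition maps.} Let $A\sim B$ and $\al=\al_{AB}$. We regard $I_A$ and $I_B$ as disjoint, even if $A=B$. Consider the pairs $(a,b)\in I_A\times I_B$ for which $U_a\cap U_b\cap Q_1$ is nonempty. These $O_\rho(1)$ open sets cover the connected set $Q_1$. The elements $k_ag_{ab}k_b^{-1}$ equal $\al+O_\rho(\Delta)$, and by \eqref{eq_develop} two of them differ by $O_\rho(e)$ when the corresponding sets meet. So there is $\ga=\al+O_\rho(\Delta)$ such that, for all these pairs,
\begin{equation}\label{eq_cross}
k_ag_{ab}=\exp(v_{ab})\,\ga\,k_b,\qquad v_{ab}=O_\rho(e).
\end{equation}
On $Q_1$ define
$$F_{AB}=\sum_{a\in I_A,\,b\in I_B}\chi_a\chi_bv_{ab}+u_A-\al_*u_B .$$

Fix $c\in I_A$. Let $a\in I_A$ and $b,b'\in I_B$ be such that the sets involved meet in $Q_1$. As in Step 2, the elements
$$v_{ca}+v_{ab}-v_{cb},\qquad v_{cb}+\Ad(\al)v_{bb'}-v_{cb'}$$
are $e$-small at $c$. Put $S_A=\sum_a\chi_av_{ca}$ and $S_B=\sum_b\chi_bv_{cb}$. By Lemma~\ref{lem_thin}, on $U_c\cap Q_1$ and modulo $e$-thin forms,
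$$\om_A\equiv dS_A,\qquad\al_*\om_B\equiv dS_B,\qquad d\sum_{a,b}\chi_a\chi_bv_{ab}\equiv dS_B-dS_A.$$
Hence
$$dF_{AB}\equiv\al_*(\om_B-du_B)-(\om_A-du_A),$$
and $\|dF_{AB}\|_{Q_1}\le\theta e$ by \eqref{eq_u}. By Lemma~\ref{lem_linear}(1) there is $\xi=O_\rho(e)$ with $\|F_{AB}-\xi\|_{Q_1}\le\theta e$. Define
$$g'_{AB}=\exp(\xi)\,\ga.$$
Replacing $\ga$ by $g'_{AB}$ in \eqref{eq_cross} changes $v_{ab}$ by $-\xi+O_\rho(e^2)$. So we may assume that \eqref{eq_cross} holds with $\ga=g'_{AB}$, and that
\begin{equation}\label{eq_F}
\|F_{AB}\|_{Q_1}\le\theta e.
\end{equation}

\medskip
\emph{Step 4. The new defect.} Let $A,B,C$ be pairwise adjacent. Transport the functions $\chi_c$, $c\in I_C$, to the coordinates of $A$ by $\al_{AB}\al_{BC}$. Let $a\in I_A$, $b\in I_B$, $c\in I_C$ satisfy $\chi_a\chi_b\chi_c\ne0$ at a point of $Q_0$. Then $v_{ab}$, $v_{bc}$ and $v_{ac}$ are all defined; for the last we use that $\psi$ has compact support in $U$ and that $\si=o(1)$.

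Expand $k_ag_{ab}g_{bc}$ and $k_ag_{ac}$ by \eqref{eq_cross}, and compare. This shows that $g'_{AB}g'_{BC}=\exp(\zeta)g'_{AC}$ with $\zeta=O_\rho(e)$, and that
$$v_{ab}+\Ad(\al_{AB})v_{bc}-v_{ac}+\zeta$$
is $e$-small at $a$. Multiply by $\chi_a\chi_b\chi_c$ and sum. We find that
$$F_{AB}+(\al_{AB})_*F_{BC}-F_{AC}+\zeta$$
is $e$-thin on $Q_0$. Indeed, the terms $u_A,u_B,u_C$ cancel, and replacing $\al_{AB}\al_{BC}$ by $\al_{AC}$ in the transport of $\chi_c$ and $u_C$ costs $O_\rho(\si e)$. By \eqref{eq_F} and \eqref{eq_const} we get $|\zeta|\le\theta e$. Thus $e(g')\le\theta e$.

\medskip
\emph{Step 5. The new deviation.} Write $g'_{AB}=\exp(\zeta)\al_{AB}$, with $\zeta=O_\rho(\Delta)$. By \eqref{eq_sigma},
$$\al_{Aa}g_{ab}=\exp(w)\,\al_{AB}\al_{Bb},\qquad w=\Ad(\al_{Aa})O(\Delta).$$
Comparing with \eqref{eq_cross}, we see that $v_{ab}+\zeta-t_a+\Ad(\al_{AB})t_b$ is $\Delta$-small at $a$. Multiply by $\chi_a\chi_b$ and sum. Then
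$$F_{AB}+\zeta-T_A+(\al_{AB})_*T_B$$
is $\Delta$-thin on $Q_1$. By \eqref{eq_T}, \eqref{eq_F} and \eqref{eq_const} we get $|\zeta|\le\theta\Delta$. Thus $\dev(g')\le\theta\si$.

Choosing $\rho$ and then $\eps$ so that $\theta\le\frac12$ completes the proof.
\end{proof}

The next statement will give uniqueness. It does not use the hypothesis on $H^2$. An \emph{extended system with error $\si'$} is a system $g$ with $g_{AA}=1$, together with elements $k_{Aa}\in G$ for all children $a$ of all $A$, such that
$$\dist(k_{Aa}g_{ab},\,g_{AB}k_{Bb})\le\si'$$
whenever $A\sim B$ and $a,b$ are adjacent children of $A,B$.

\begin{proposition}\label{prop_gauge}
Let $\rho$ be small, and let $\eps$ and $\Delta\ge\si$ be small in terms of $\rho$. Let $(g,k)$ and $(\tilde g,\tilde k)$ be extended systems with error $\si'\le\Delta$, whose elements are within $\Delta$ of the corresponding $\al_{AB}$ and $\al_{Aa}$. Then there are $h_A\in G$ with
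$$\dist(h_A,1)\le\Delta,\qquad\dist(h_Ag_{AB},\,\tilde g_{AB}h_B)\le\si'\quad\text{for all }A\sim B.$$
\end{proposition}

\begin{proof}
Let $(h_A)$ be any family with $\dist(h_A,1)\le\Delta$, and put
$$e=\si'+\sup\dist(h_Ag_{AB},\tilde g_{AB}h_B)=O(\Delta).$$
We construct $(h'_A)$ with $\dist(h_A',1)\le\theta\Delta$ and $\dist(h'_Ag_{AB},\tilde g_{AB}h'_B)\le\theta e$. Once $\theta\le\frac12$, iterating from $h=1$ and taking a cluster point proves the proposition.

For $a\in I_A$ put $\ga_a=\tilde k_{Aa}h_ak_{Aa}^{-1}$. Then $\log\ga_a$ is $\Delta$-small at $a$. For $A\sim B$ and adjacent children $a,b$, the hypotheses give
\begin{equation}\label{eq_gamma}
\ga_ag_{AB}=\exp(w)\,\tilde g_{AB}\ga_b,\qquad w\text{ is $e$-small at }a.
\end{equation}
Take $A=B$ first. By the connectedness of $Q_2$ we can write $\ga_a=\exp(v_a)h'_A$ with $v_a=O_\rho(e)$. Moreover $v_a-v_b$ is $e$-small at $a$ when $U_a$ meets $U_b$. So the function $Y_A=\sum_a\chi_av_a$ has $e$-thin differential. By Lemma~\ref{lem_linear}(1), after changing $h'_A$ by $O_\rho(e)$ we have $\|Y_A\|_{Q_2}\le\theta e$.

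Now write $h'_Ag_{AB}=\exp(\zeta)\tilde g_{AB}h'_B$. By \eqref{eq_gamma}, $v_a+\zeta-\Ad(\al_{AB})v_b$ is $e$-small at $a$. So $Y_A+\zeta-(\al_{AB})_*Y_B$ is $e$-thin on $Q_1$, and $|\zeta|\le\theta e$ by \eqref{eq_const}.

Likewise $v_a+\log h'_A$ is $\Delta$-small at $a$. So $Y_A+\log h'_A$ is $\Delta$-thin, and $|\log h'_A|\le\theta\Delta$.
\end{proof}

\section{The proof of Theorem~\ref{thm_general}}\label{sec_charts}

Fix $\rho$ as in Section~\ref{sec_cocycle}. Let $E\subset N$ be a closed Euclidean ball about $o$ that contains the $1$-neighborhood of $U$. A sequence $A_j=(x_j,r_j)$ of admissible pairs is \emph{descending} if $r_{j+1}=r_j/2$ and $d(x_j,x_{j+1})\le r_j$.

\begin{lemma}\label{lem_contract}
Let $g$ be a system with $\dev(g)=o(1)$, let $(A_j)$ be descending, and put
$$\ga_j=g_{A_0A_1}\cdots g_{A_{j-1}A_j}.$$
Then the diameters of the sets $\ga_j(E)\subset N$ tend to $0$, and these sets have a unique common point $p$. If $x_j=x_1$ for all $j\ge1$, then $p=\phi_{A_0}(x_1)+o(1)$.
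\end{lemma}

\begin{proof}
The argument of Lemma~\ref{lem_children}(1) gives $J$, independent of $\eps$, such that $\al_{A_jA_{j+J}}$ is $\frac14$-Lipschitz on $E$ and maps $E$ into the $\frac12$-neighborhood of $U$. The product of the corresponding $J$ elements of $g$ is within $o(1)$ of this map. So it maps $E$ into $E$ and is $\frac12$-Lipschitz.

Hence $\ga_{j+J}(E)\subset\ga_j(E)$, and the diameters decay geometrically. Since $\ga_{j+1}(o)\in\ga_j(E)$, the points $\ga_j(o)$ converge to a point of every $\ga_j(E)$.

If the centers are constant for $j\ge1$, then each block of $J$ factors after the first factor moves $o$ by $o(1)$. Therefore $p=g_{A_0A_1}(o)+o(1)=\phi_{A_0}(x_1)+o(1)$.
\end{proof}

\subsection{Existence}
Let $g$ be the cocycle of Corollary~\ref{cor_cocycle}. For $A=(x,r)$ and $y\in B(x,r)$, consider the descending sequence $A_0=A$, $A_j=(y,2^{-j}r)$. Let $f_A(y)$ be the point given by Lemma~\ref{lem_contract}. Then
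\begin{equation}\label{eq_close}
f_A=\phi_A+o(1)\quad\text{on }B(x,r).
\end{equation}

\emph{Transition maps.} We claim that for $A\sim B$,
\begin{equation}\label{eq_trans}
f_A=g_{AB}f_B\quad\text{on }B(x_A,r_A)\cap B(x_B,r_B).
\end{equation}
We may assume $r_B\le r_A$. Form the sequences $(A_j)$ and $(B_j)$ for the same point $y$, with products $\ga_j^A$ and $\ga_j^B$. Any three consecutive terms of $A_0,B_0,A_1,B_1,\dots$ are pairwise adjacent. So the cocycle relation gives $\ga^A_jg_{A_jB_j}=g_{AB}\ga^B_j$. Evaluating at $o$ and letting $j\to\infty$ proves \eqref{eq_trans}. In particular
\begin{equation}\label{eq_zoom}
f_A=\ga_jf_{A_j}\quad\text{on }B(x,r)\cap B(y,2^{-j}r).
\end{equation}

\emph{Continuity and injectivity.} By \eqref{eq_close} and \eqref{eq_zoom}, $f_A$ maps $B(x,r)\cap B(y,2^{-j}r)$ into $\ga_j(E)$. So $f_A$ is continuous. Let $y'\ne y$ be another point of $B(x,r)$. If $d(y,y')\ge r/2$, then \eqref{eq_close} gives $f_A(y)\ne f_A(y')$. Otherwise choose $j\ge1$ with $2^{-j-1}r\le d(y,y')<2^{-j}r$. Then $f_{A_j}$ separates the two points, and by \eqref{eq_zoom} so does $f_A$.

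\emph{Openness.} Let $E_0$ be a Euclidean ball about $o$ contained in $B_{d'}(o,1/8)$ for all normalized $d'$. We show that the image of each $f_B$ contains $E_0$. Since $f_B(x_B)=o(1)$, it then follows from \eqref{eq_zoom} that $f_A$ is open.

Let $z_0\in E_0$ and $B_0=B$. Given $B_j=(x_j,r_j)$ and $z_j\in E_0$, choose $x_{j+1}\in B(x_j,r_j/4)$ with $\phi_{B_j}(x_{j+1})=z_j+o(1)$. Put
$$B_{j+1}=(x_{j+1},r_j/2),\qquad z_{j+1}=g_{B_jB_{j+1}}^{-1}z_j.$$
Then $z_{j+1}=o(1)$ lies in $E_0$. By compactness of closed balls, the $x_j$ converge to a point $y$, and $d(x_j,y)\le r_j/2$. By \eqref{eq_trans}, both $z_0$ and $f_B(y)$ lie in $g_{B_0B_1}\cdots g_{B_{j-1}B_j}(E)$ for every $j$. Lemma~\ref{lem_contract} gives $f_B(y)=z_0$.

Thus the $f_A$ are homeomorphisms onto open sets. If $y$ lies in the domains of $f_A$ and $f_B$, then $A_i\sim B_j$ for suitable $i,j$. So by \eqref{eq_trans} and \eqref{eq_zoom} the two charts differ near $y$ by an element of $G$. They define a $(G,M)$-structure.

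Finally fix $\eps'$, and let $A=(x,r)$ and $B=(x,r/\eps')$ be admissible. The chart $\al_{AB}f_B$ is $o(1)$-close to $\phi_A$ on $B(x,r/\eps')$. After a left translation by $o(1)$ it is an $\eps'$-chart at $(x,r)$, provided that $\eps$ is small. So the structure is $\eps'$-adapted.

\subsection{Uniqueness}\label{subsec_unique}
We show that for small $\eps$ there is at most one $\eps$-adapted structure. Given such a structure, shrink $\tau$ so that it has a chart which is an $\eps$-chart at each admissible $A$. Composing with an affine map from Lemma~\ref{lem_transition}, we obtain a chart $f_A$ with $f_A=\phi_A+o(1)$ on any fixed multiple of $B(x_A,r_A)$.

Let $W\subset N$ be a fixed open Euclidean ball about $o$. For small $\eps$ the set $f_A^{-1}(W)$ is relatively compact in the domain of $f_A$. So $f_A:f_A^{-1}(W)\to W$ is proper and open, hence a homeomorphism. In particular, any fixed multiple of $B(x_A,r_A)$ lies in a connected subset of a larger fixed multiple.

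It follows that there are single elements $g_{AB},k_{Aa}\in G$ with $f_A=g_{AB}f_B$ and $f_A=k_{Aa}f_a$ on $B(x_A,Rr_A)$, for any $R$ fixed in advance. By Lemma~\ref{lem_topology} they are within $o(1)$ of $\al_{AB}$ and $\al_{Aa}$. They form an extended system with error $0$, and $g$ is a cocycle.

Let $\tilde f_A,\tilde g,\tilde k$ come from a second $\eps$-adapted structure. Proposition~\ref{prop_gauge} gives $h_A=1+o(1)$ with $h_Ag_{AB}=\tilde g_{AB}h_B$. For $y\in B(x_A,r_A)$ and $j\ge1$,
$$f_A(y)=\ga_jf_{A_j}(y),\qquad h_A^{-1}\tilde f_A(y)=\ga_j\,h_{A_j}^{-1}\tilde f_{A_j}(y).$$
Both points lie in $\ga_j(E)$ for all $j$. Hence $\tilde f_A=h_Af_A$, and the two structures coincide. This proves Theorem~\ref{thm_general}.\qed

\section{Real, complex and quaternionic flag manifolds}\label{sec_flags}

We use Kostant's theorem in the following form \cite{Ko}, \cite[Section 3.3]{CS}. Let $\fg$ be a complex semisimple Lie algebra, graded so that the simple roots have degree $0$ or $1$, and let $\fn=\fg_{<0}$. The components of $H^k(\fn;\fg)$ are indexed by the highest roots $\beta_0$ of the simple ideals and by certain Weyl group elements $w$ of length $k$. The component for $(\beta_0,w)$ has degree
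\begin{equation}\label{eq_kostant}
\sum_{\beta\in\Phi_w}\deg\beta-\deg(w\beta_0),\qquad\Phi_w=\{\beta>0\mid w^{-1}\beta<0\}.
\end{equation}
Real algebras are handled by complexification. If $H^1(\fn;\fg)$ lies in negative degrees and every simple ideal meets $\fn$, then $\fg$ is the prolongation of $\fn$ \cite{Y}.

\begin{lemma}\label{lem_kostant}
Let $\fg$ be a real simple Lie algebra with simply laced complexification, graded so that $\fn=\fg_{<0}$ is a Carnot algebra of step $s$. If $s\ge3$, then $\fg$ is the prolongation of $\fn$. If $s\ge6$, then $H^2(\fn;\fg)$ is concentrated in negative degrees. For the minimal parabolic subalgebra of $\mathfrak{sl}(n,\HH)$, the latter holds when $n\ge5$.
\end{lemma}

\begin{proof}
We have $\deg\beta_0=s$. A simple reflection lowers the degree of a nonsimple positive root by at most $1$. If $w=s_i$, then $\Phi_w$ consists of the simple root $\beta_i$, so \eqref{eq_kostant} is at most $1-(s-1)$. If $w=s_is_j$, then $\Phi_w=\{\beta_i,s_i\beta_j\}$, so \eqref{eq_kostant} is at most $3-(s-2)$.

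In the quaternionic case the complexification is $\mathfrak{sl}(2n,\C)$ and $s=n-1$. The simple roots of degree $1$ are $\beta_2,\beta_4,\dots,\beta_{2n-2}$. No two of them are adjacent, and all are orthogonal to $\beta_0$. So $\deg(s_i\beta_j)\le1$ and $\deg(s_j\beta_0)=s$. Hence \eqref{eq_kostant} is at most $2-(s-1)=4-n$ for $k=2$.
\end{proof}

Let $N$ be the $n\times n$ unitriangular group over $F\in\{\R,\C,\HH\}$, with $n\ge4$. Its step is $n-1$. So $\fg=\mathfrak{sl}(n,F)$, and $M$ is the manifold $\f_F$ of complete flags in $F^n$. The group $G$ is generated by $\operatorname{PGL}(n,F)$, the orthogonal complement map and, for $F=\C$, complex conjugation. By \cite[Theorems 1.3 and 7.1]{KMX}, every quasiconformal homeomorphism $N\to N$ is affine. So the families $\D_\eta$ are allowed. We prove the following statement, which contains Theorem~\ref{thm_main} and its corollaries.

\begin{theorem}
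Let $n\ge7$ if $F=\R$ or $\C$, and let $n\ge5$ if $F=\HH$. Then Theorem~\ref{thm_main} and Corollary~\ref{cor_pointwise} hold for $N$ and $\f_F$. A compact, connected, simply connected space with $\eta$-quasisymmetric $N$-tangents is homeomorphic to $\operatorname{Spin}(n)$, $\f_\C$ or $\f_\HH$ respectively.
\end{theorem}

\begin{proof}
Let $X$ be locally compact with $\eta$-quasisymmetric $N$-tangents. Then $X$ is $\eps$-flat for $\D_\eta$ and every $\eps$. Otherwise there would be $x_k\to x$ and $r_k\to0$ with no $\eps$-chart at $(x_k,r_k)$, contrary to the hypothesis. By Theorem~\ref{thm_general} and Lemma~\ref{lem_kostant}, $X$ has an $\eps'$-adapted structure for each small $\eps'$. Being $\eps'$-adapted becomes weaker as $\eps'$ grows, so by uniqueness these structures coincide.

Let $h:X\to Y$ be a locally quasisymmetric homeomorphism between two such spaces. Let $x_k\to x$ and $r_k\to0$, and let $s_k$ be the diameter of $h(B(x_k,r_k))$. Choose normalized $\eps_k$-charts $\phi_k$ at $(x_k,r_k)$ and $f_k$ at $(h(x_k),s_k)$, where $\eps_k\to0$ and $f_k$ belongs to the flag structure of $Y$. By equicontinuity of quasisymmetric maps, the relations $\{(\phi_ky,f_kh(y))\}$ subconverge to a quasisymmetric homeomorphism $u$ of $N$. It is affine. So $u^{-1}f_kh$ is a chart of the pulled back structure, and along the subsequence it approaches $\phi_k$ on every fixed multiple of $B(x_k,r_k)$. Hence the pulled back structure is adapted, and by uniqueness it is the structure of $X$.

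If $X$ is compact, connected and simply connected, the developing map $X\to\f_F$ is a local homeomorphism from a compact space. So it is a universal covering. The manifolds $\f_\C$ and $\f_\HH$ are simply connected, and $\f_\R$ is a finite quotient of $\operatorname{SO}(n)$.

Finally assume the hypothesis of Corollary~\ref{cor_pointwise}. Since $N$ is connected, each $\eta_x$ may be replaced by one of the functions $\eta_j(t)=j\max(t^j,t^{1/j})$, $j\in\mathbb N$ \cite[Theorem 11.3]{H}. Let $\eps_j$ be a small value of $\eps$ for which Theorem~\ref{thm_general} applies with $\D_{\eta_j}$. Let $Z_{jk}$ be the set of $x$ that have $(\eps_j/4)$-charts for $\D_{\eta_j}$ at $(x,r)$ for all $r\le1/k$. These sets cover $X$.

A point of $\overline{Z_{jk}}$ has $\eps_j$-charts at the same scales: take a chart at a very close point of $Z_{jk}$ and compose it with a left translation. So the interior of $\overline{Z_{jk}}$ is $\eps_j$-flat and has a flag structure. By Baire's theorem the union of these interiors is dense. A maximal disjoint family of nonempty open sets, each contained in one of them, has dense union and carries a flag structure.
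\end{proof}

\section{The cases $n=4,5,6$}\label{sec_sharp}

We now prove Theorem~\ref{thm_sharp}. Let $F=\R$ and $4\le n\le6$, so that $\fg=\mathfrak{sl}(n,\R)$. Let $X_{ij}$, $i<j$, be the elementary matrices. The examples are deformations of $\fn$ by one of Kostant's cocycles, a construction used by Kruglikov and The \cite{KT}. Put
$$\Psi=X_{23}^*\wedge X_{13}^*\otimes X_{3n},$$
a cochain of degree $6-n\ge0$.

The form $X_{23}^*\wedge X_{13}^*$ is closed, and $X_{3n}$ commutes with all $X_{ij}$ except $X_{13}$ and $X_{23}$. So $\partial\Psi=0$. Under the diagonal torus, with standard characters $\lambda_i$, the cochain $\Psi$ has weight $3\lambda_3-\lambda_1-\lambda_2-\lambda_n$. No weight of $\mathcal C^1$ has a coefficient $3$. Hence
\begin{equation}\label{eq_nonexact}
\Psi\notin\partial\,\mathcal C^1.
\end{equation}

Since $\Psi(X_{3n},\cdot)=0$, the formula $[\cdot,\cdot]_t=[\cdot,\cdot]+t\Psi$ defines a Lie bracket on $\fn$. It is nilpotent, because it respects any grading that gives the $X_{i,i+1}$ positive weights $w_i$ with $w_1+2w_2=w_3+\dots+w_{n-1}$. Let $N_t=(\fn,*)$ be the corresponding group in exponential coordinates, with the Carnot--Carath\'eodory distance $d_t$ defined by $V_1$.

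The map $\delta_{1/r}$ is an isometric isomorphism from $(N_t,d_t/r)$ onto $N_{tr^{6-n}}$. Also $d_t\to d_{CC}$ locally uniformly as $t\to0$, since the left invariant frames converge smoothly. So for each $\eps$ and all small $t$, the maps
$$\phi_{(x,r)}(y)=\delta_{1/r}(x^{-1}*y),\qquad r\le2,$$
are $\eps$-charts of $N_t$. If $n=4,5$, all weak tangents of $N_t$ are isometric to $N$. It therefore suffices to prove the following.

\begin{proposition}
If $\eps$ is small, and $t>0$ is small in terms of $\eps$, then $N_t$ has no $\eps$-adapted flag structure.
\end{proposition}

\begin{proof}
Fix $\rho$ and $\eps$ so small that Proposition~\ref{prop_gauge} and Subsection~\ref{subsec_unique} apply. Neither uses $H^2$. Constants may now depend on $\rho$ and $\eps$. Let $R$ be large, and suppose that $N_t$ has an $\eps$-adapted structure.

Rescaling the metric replaces $t$ by a positive number that is no larger. After doing so, we can choose $\tau$ such that all admissible radii are at most $2$, and the pairs $(x,1)$ with $x\in B(o,2R)$ are admissible. Use the charts $\phi_{(x,r)}$ above, and take
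$$\al_{AB}=\ell_{\phi_A(x_B)}\circ\delta_{r_B/r_A}.$$
The laws of $N_t$ and $N$ differ by $O(t)$ on bounded sets, so $\si=O(t)$.

Apply Proposition~\ref{prop_gauge}, with $\si'=\si$, to the extended system of the flag structure and to $\al$. We obtain a cocycle $h_Ag_{AB}h_B^{-1}=\al_{AB}+O(t)$. Restricting to radius $1$ gives an exact cocycle
$$g_{xy}=x^{-1}*y+O(t),\qquad x,y\in B(o,2R),\quad d_t(x,y)\le3,$$
where $x^{-1}*y$ is regarded as an element of $N\subset G$. The constants do not depend on $R$ or $t$.

Take a partition of unity $(\chi_y)$ on $N_t$, subordinate to unit balls about the points $y$ of a net, with bounded overlap and bounded left invariant derivatives. For $x\in B(o,R)$ and $p\in B(x,1)$, let $\Phi_x(p)\in G$ be the Riemannian center of mass \cite{Ka} of the points $g_{xy}\cdot(y^{-1}*p)$, with weights $\chi_y(p)$. Each of these points is $O(t)$-close to $x^{-1}*p$ in $C^1$ as a function of $p$, and so is $\Phi_x$. By left invariance of the metric on $G$, we have $\Phi_x=g_{xx'}\Phi_{x'}$ on overlaps.

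Hence the forms $\Phi_x^{-1}d\Phi_x$ define a smooth $\fg$-valued form $\om$ on $B(o,R)$ with $d\om+\frac12[\om,\om]=0$. Evaluating at $p=x$ shows that $\om=\vartheta+t\beta$, where $\vartheta$ is the Maurer--Cartan form of $N_t$ and $\beta=O(1)$ in the left invariant coframe. Regard $\beta$ as a $\mathcal C^1$-valued function. Since $d\vartheta+\frac12[\vartheta,\vartheta]_t=0$, the flatness of $\om$ reads
$$\Psi=\partial\beta+\sum_iX_i^*\wedge X_i\beta+O(t),$$
where the $X_i$ are left invariant on $N_t$.

Average this identity against a fixed smooth probability density dilated by $\delta_R$ and supported in $B(o,R)$. The $X_i$ are divergence free, so integration by parts gives
$$\Psi=\partial\bar\beta+O(1/R)+O_R(t)$$
for some $\bar\beta\in\mathcal C^1$. If $R$ is large and $t$ is small in terms of $R$, this contradicts \eqref{eq_nonexact}.
\end{proof}

\end{document}
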